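\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\def\irr{{\rm irr}}
\def\trdeg{{\rm trdeg}}
\def\Sym{{\rm Sym}}
\def\Aut{{\rm Aut}}
\def\Gr{{\rm Gr}}
\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\kk{\mathbf{k}}
\def\KK{\mathbf{K}}

\begin{document}
\title{Rationally connected varieties without rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct, in every positive characteristic, smooth projective rationally connected varieties that contain no rational surface. This solves the positive characteristic case of a problem of Koll\'ar. We show that the rational curves on these varieties have bounded degree. We also obtain, for every $m$, rationally connected varieties that are covered by $m$-dimensional linear spaces and have no unirational subvariety of dimension $m+1$.
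\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $q$ be a power of $p$. For a vector $x=(x_1,\dotsc,x_N)$ we write $x^{(q)}=(x_1^q,\dotsc,x_N^q)$. Varieties, and in particular curves and surfaces, are irreducible and reduced. For a variety $S$ let $\irr(S)$ be the least degree of $k(S)$ over a purely transcendental extension of $k$. Thus $\irr(S)=1$ means that $S$ is rational, and for a curve $\irr(S)$ is its gonality.

A proper variety $X$ is \emph{rationally connected} if there are a variety $T$ and a morphism $\PP^1\times T\rightarrow X$ such that the induced morphism $\PP^1\times\PP^1\times T\rightarrow X\times X$ is dominant, compare \cite{KollarBook}, IV.3. Two general points of $X$ then lie on an irreducible rational curve. A variety is \emph{unirational} if it is dominated by a projective space. Neither definition requires separability.

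A unirational variety of dimension at least two is swept out by images of rational surfaces. Koll\'ar proposed to distinguish the two notions by finding a rationally connected variety which is not swept out by rational surfaces, see \cite{KollarSimplest}, 7 and the introduction of \cite{BR}. The problem was posed over $\mathbb{C}$, where the usual candidates are Fano hypersurfaces of large degree. Beheshti and Starr \cite{BS} show that a general point of a general Fano hypersurface of index one and large dimension lies on no image of a del Pezzo surface, and on no rational surface ruled by curves of low degree. Beheshti and Riedl \cite{BR} obtain further restrictions. These results exclude particular kinds of rational surfaces. In positive characteristic we exclude all of them, through every point.

\begin{thm}\label{thmmain}
There is an integer $n\geq 2$ with the following property. For every prime $p$ and every $D\geq 1$ there is a smooth rationally connected complete intersection $X$ of dimension $n$ in a projective space over $\overline{\mathbb{F}}_p$ such that, over every algebraically closed field $k\supseteq\overline{\mathbb{F}}_p$,
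\begin{enumerate}
\item every curve in $X_k$ of gonality at most $D$ has degree at most $\deg X$,
\item if $S$ is a variety with $\irr(S)\leq D$, the image of every rational map $S\dashrightarrow X_k$ has dimension at most $1$.
\end{enumerate}
In particular, the rational curves in $X_k$ form finitely many families, and $X_k$ contains no rational or unirational surface.
\end{thm}

The examples have the following form. Let $B=(B_1,\dotsc,B_r)$ be a tuple of forms $B_i(x,y)$ of bidegree $(a,a)$ in two sets of $N$ variables. Let
\begin{equation*}
X_q(B)=\{x\in\PP^{N-1}\mid B_1(x,x^{(q)})=\dotsb=B_r(x,x^{(q)})=0\}.
\end{equation*}
The simplest variety of this kind is the Fermat hypersurface of degree $q+1$, whose unirationality goes back to Shioda \cite{Shioda}. In \cite{Cheng}, Cheng studies equations of such shapes systematically. He proves that the general complete intersection of a given shape is unirational once $N$ is sufficiently large. We work in a different range: the ratio $N/r$ is fixed and $r$ is large. Theorem \ref{thmmain} is deduced from the case $m=1$ of the following result.

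\begin{thm}\label{thmci}
For every $m\geq 1$ there are positive integers $a,r,N,M$ with $N-r\geq 3$, and for every $D\geq 1$ a number $q_0$, all independent of $k$, such that the following holds. Let $q\geq q_0$, let $B$ be general, and let $X=X_q(B)$.
\begin{enumerate}
\item $X$ is a smooth rationally connected variety of dimension $N-r-1$. Every point of $X(k)$ lies on a linear space $\PP^m\subseteq X$.
\item The intersection of $X$ with any linear subspace of $\PP^{N-1}$ of dimension less than $M$ has dimension at most $m$.
\item Let $L$ be an extension of degree at most $D$ of a rational function field $k(c)$. Then the coordinates of any point of $X(L)$ span a $k$-subspace of $L$ of dimension at most $M$.
\end{enumerate}
Assertions (2) and (3) also hold over every algebraically closed extension of $k$.
\end{thm}

Here general means that $B$ lies in a dense open subset, so $k=\overline{\mathbb{F}}_p$ is allowed. For arbitrary $m$ we obtain that the largest dimension of a unirational subvariety of a rationally connected variety can be prescribed.

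\begin{thm}\label{thmm}
Let $X$ be as in Theorem \ref{thmci}. If $S$ is a variety with $\irr(S)\leq D$, the image of every rational map $S\dashrightarrow X$ has dimension at most $m$.
\end{thm}

The main step is Theorem \ref{thmci} (3), because the degree of the curve is not bounded in advance. We let $q$ tend to infinity and pass to an ultraproduct of Frobenius maps, as in Hrushovski's work \cite{Hrushovski}. The resulting field has two filtrations, one by order of inseparability and one by degree. Frobenius shifts both, and the rationality of $k(c)$ makes them independent of each other. From a curve with large linear span we then extract a finite set of solutions of $B(x,y)=0$ that is too large for general $B$. We also use a sumset inequality of Ruzsa \cite{Ruzsa}.

For large $q$ the canonical bundle of our examples is ample. They are therefore not separably rationally connected, and we make no claim about characteristic zero. The dimension $n$ given by the proof is very large, and the proof gives no explicit value for $q_0$.

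\section{The varieties $X_q(B)$}
\subsection{Notation and choice of the constants}\label{secnot}
Fix $m\geq 1$. For an integer $a\geq m+2$ put
\begin{equation*}
E=\max\left\{(a+1)^2(2a+1),\ \binom{a+m}{m}^2\right\},\qquad C=E+2.
\end{equation*}
We choose $a$ so large that
\begin{equation}\label{gla}
\binom{a-1}{m+1}\binom{a+m+1}{m+1}>2(m+2)C.
\end{equation}
This is possible since the left hand side grows like $a^{2m+2}$ and the right hand side like $a^{\max(3,2m)}$. For $m=1$ one can take $a=60$. For an integer $\lambda\geq 2$ let $\mu(\lambda)=\lambda^{2C(1+\lambda)}$. We set
\begin{gather*}
\mu_1=\mu(2C),\qquad \mu_2=\mu(2C\mu_1),\qquad M=(2C\mu_1+1)\mu_2,\\
s_M=\binom{M+a-1}{a}^2,\qquad r=Cs_M,\qquad N=(E+1)r.
\end{gather*}
Note that $\mu_1\leq\mu_2\leq M$ and $(2C\mu_2+1)\mu_1\leq M$. We always assume $q>2a$.

For vector spaces $P$ and $Q$ let $R(P,Q)=\Sym^a(P^*)\otimes \Sym^a(Q^*)$ be the space of forms of bidegree $(a,a)$ on $P\times Q$. Let $\mathbb{A}$ be the affine space over $\ZZ$ of $r$-tuples $B$ of such forms in two sets of $N$ variables. For an algebraically closed field $\Lambda$ and $B\in\mathbb{A}(\Lambda)$ consider the following condition.
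\begin{itemize}
\item[$(*)$] For all nonzero subspaces $P,Q\subseteq\Lambda^N$ of dimension at most $M$, the restrictions of $B_1,\dotsc,B_r$ span a subspace of $R(P,Q)$ of codimension at most $C(\dim P+\dim Q)$.
\end{itemize}
This condition does not involve $q$.

\begin{lemma}\label{lemU}
The tuples satisfying $(*)$ are the geometric points of an open subscheme $U\subseteq\mathbb{A}$, and $U(\Lambda)\neq\emptyset$ for every algebraically closed field $\Lambda$.
\end{lemma}
\begin{proof}
Fix $u=\dim P$ and $u'=\dim Q$. The triples $(B,P,Q)$ for which the inequality fails are defined by a rank condition, so they form a closed set. Its image in $\mathbb{A}$ is closed because Grassmannians are proper. This proves the first assertion.

Let $s=\dim R(P,Q)\leq s_M$ and $e=C(u+u')+1$. We may assume $e\leq s$. Restriction of forms to $P\times Q$ is surjective, and the $r\times s$ matrices of rank at most $s-e$ have codimension
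\begin{equation*}
e(r-s+e)>C(u+u')(r-s_M)=(u+u')N.
\end{equation*}
The pairs $(P,Q)$ form a variety of dimension at most $(u+u')N$. Hence the image is a proper subset of $\mathbb{A}_{\Lambda}$.
\end{proof}

We prove Theorem \ref{thmci} (2) and (3) for every $B\in U(k)$. The last assertion of that theorem is then automatic.

Let $\Lambda\subseteq\Omega$ be algebraically closed fields and $x\in\PP^{N-1}(\Omega)$. We represent $x$ by a vector with one coordinate equal to $1$. Let $L_{\Lambda}(x)\subseteq\Omega$ be the $\Lambda$-span of its coordinates, and let $\rho_{\Lambda}(x)=\dim L_{\Lambda}(x)$. Let $H_{\Lambda}(x)$ be the smallest subspace of $\Omega^N$ that contains $x$ and is defined over $\Lambda$. Its dimension is $\rho_{\Lambda}(x)$, and we also regard it as a subspace of $\Lambda^N$. The product of two $\Lambda$-subspaces of $\Omega$ is the span of the products of their elements. The \emph{locus} over $\Lambda$ of an $\Omega$-valued point of a $\Lambda$-variety is the smallest closed $\Lambda$-subvariety containing it.

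We use $(*)$ in the following two ways.

\begin{lemma}\label{lemupper}
Let $B\in U(\Lambda)$.
\begin{enumerate}
\item Let $x,y\in\PP^{N-1}(\Omega)$ with $B(x,y)=0$ and $\rho_{\Lambda}(x),\rho_{\Lambda}(y)\leq M$. Then
\begin{equation*}
\dim L_{\Lambda}(x)L_{\Lambda}(y)\leq\dim L_{\Lambda}(x)^aL_{\Lambda}(y)^a\leq C(\rho_{\Lambda}(x)+\rho_{\Lambda}(y)).
\end{equation*}
\item Let $P,Q\subseteq\Lambda^N$ have dimension at most $M$. Let $(x_j,y_j)\in P\times Q$ for $1\leq j\leq n$ be zeros of $B$ such that the tensors $x_j\otimes y_j$ are linearly independent. Then $n\leq C(\dim P+\dim Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first inequality in (1) holds because both spaces $L_{\Lambda}(x)$ and $L_{\Lambda}(y)$ contain $1$. Evaluation at $(x,y)$ maps $R(H_{\Lambda}(x),H_{\Lambda}(y))$ onto $L_{\Lambda}(x)^aL_{\Lambda}(y)^a$ and annihilates the $B_i$. This gives the second inequality.

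For (2) choose linear forms $\ell,\ell'$ with $\ell(x_j)\ell'(y_j)\neq 0$ for all $j$. The forms $\ell(x)^{a-1}\ell'(y)^{a-1}\beta(x,y)$ with $\beta$ bilinear show that evaluation at the $n$ pairs is a surjection $R(P,Q)\rightarrow\Lambda^n$. It also annihilates the $B_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thmci} (1)}
The forms $B_1(x,x^{(q)})$, for varying $B_1$, include all monomials $x_i^{a(q+1)-1}x_j$. Thus they define a closed embedding of $\PP^{N-1}$. By Bertini's theorem, $X$ is smooth and irreducible of dimension $N-r-1$ for general $B$.

We next construct the linear spaces. Let $P=\langle v_0,\dotsc,v_{j-1}\rangle$ be of dimension $j\leq m$, and assume that $B$ vanishes on $P\times P^{(q)}$. For $j=1$ this just means $[v_0]\in X$. For $v_j$ in a fixed complement of $P$, consider the coefficients of
\begin{equation*}
B_i\Big(\sum_{\alpha=0}^jt_{\alpha}v_{\alpha},\ \sum_{\alpha=0}^jt'_{\alpha}v_{\alpha}^{(q)}\Big)
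\end{equation*}
as a polynomial in the $t_{\alpha}$ and $t'_{\alpha}$. Each of them is zero or a form of positive degree in $v_j$. For all $i$ together these are at most $rE$ forms in $N-j>rE$ variables, so they have a common zero $v_j\neq 0$. By induction, $[v_0]$ lies on a linear space $\PP^m\subseteq X$.

It remains to prove rational connectedness. For a linearly independent quadruple $v=(v_0,v_1,v_2,v_3)$ in $k^N$ let
\begin{equation*}
\gamma_v(c)=v_0+cv_1+c^qv_2+c^{q+1}v_3.
\end{equation*}
This defines a morphism $\PP^1\rightarrow\PP^{N-1}$ with $0\mapsto[v_0]$ and $\infty\mapsto[v_3]$. Such curves are familiar from Hermitian surfaces, see \cite{Ojiro}. The value of a form of bidegree $(a,a)$ at $(\gamma_v,\gamma_v^{(q)})$ is a linear combination of the monomials
\begin{equation}\label{glmon}
c^{i+qj+q^2l},\qquad 0\leq i,l\leq a,\quad 0\leq j\leq 2a.
\end{equation}
As $q>2a$, these are $E_0=(a+1)^2(2a+1)$ distinct monomials. Extend $v$ to a basis $(v_{\alpha})$ of $k^N$. Let $X_{\alpha}$ be the coordinates dual to $(v_{\alpha})$ and $Y_{\alpha}$ those dual to $(v_{\alpha}^{(q)})$. The first and the last monomial in (\ref{glmon}) are the values of $X_0^aY_0^a$ and $X_3^aY_3^a$.

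{\bf Claim.} {\it Each other monomial in (\ref{glmon}) is the value of a monomial of bidegree $(a,a)$ in $X_0,\dotsc,X_3,Y_0,\dotsc,Y_3$ that involves one of $X_1,X_2,Y_1,Y_2$.}

For $0\leq i,j\leq a$ and $e=\max(0,i+j-a)$, the value of $X_0^{a-i-j+e}X_1^{i-e}X_2^{j-e}X_3^e$ is $c^{i+qj}$. This monomial involves $X_1$ or $X_2$ unless $(i,j)$ is $(0,0)$ or $(a,a)$. The same holds for the $Y_{\alpha}$ with $c$ replaced by $c^q$. Products of these monomials prove the claim, except possibly for $(i,j,l)=(a,a,0)$ and $(0,a,a)$. In these two cases we take $X_1^aY_1^a$ and $X_2^aY_2^a$.

Let $I$ be the space of pairs $(B,v)$ with $B(\gamma_v,\gamma_v^{(q)})=0$. Let $J$ be the space of triples $(B,v_0,v_3)$ with $v_0,v_3$ linearly independent and $[v_0],[v_3]\in X_q(B)$. By the claim, $I$ is a vector bundle over the variety of independent quadruples. Similarly, $J$ is a vector bundle over the variety of independent pairs. Thus both are irreducible, and with $\delta=\dim\mathbb{A}_k$ we have
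\begin{equation*}
\dim I=\delta+4N-rE_0,\qquad \dim J=\delta+2N-2r.
\end{equation*}
We show that the projection $\pi:I\rightarrow J$ is dominant. Since
\begin{equation*}
\dim I\times_JI\geq 2\dim I-\dim\overline{\pi(I)},
\end{equation*}
it is enough to prove $\dim I\times_JI\leq 2\dim I-\dim J$. A point of $I\times_JI$ consists of $B$ and two quadruples $v$ and $v'=(v_0,v_1',v_2',v_3)$. We distinguish two cases.

{\bf Case 1.} The six vectors are linearly independent.

Choose the basis above so that it contains $v_1'$ and $v_2'$. The monomials given by the claim for $v$ vanish on $(\gamma_{v'},\gamma_{v'}^{(q)})$, and conversely. Together with $X_0^aY_0^a$ and $X_3^aY_3^a$ they show that the two curves impose at least $2E_0-2$ independent conditions on each $B_i$. So this part of $I\times_JI$ has dimension at most
\begin{equation*}
\delta+6N-r(2E_0-2)=2\dim I-\dim J.
\end{equation*}

{\bf Case 2.} The six vectors are linearly dependent.

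For given $v$, such pairs $(v_1',v_2')$ lie in a variety of dimension $N+5$. As $N\geq (E_0+1)r$, we have $N+5\leq 2N-rE_0+2r=\dim I-\dim J$. So the same bound holds for this part.

Hence $\pi(I)$ contains a dense open subset of $J$. The morphism $J\rightarrow\mathbb{A}_k$ is dominant, so for general $B$ this open subset meets the fiber $J_B$. This fiber is an open subset of the square of the affine cone over $X$, and hence irreducible. Therefore some irreducible component $T$ of the fiber $I_B$ dominates $X\times X$. The curves $\gamma_v$ parametrized by $T$ show that $X$ is rationally connected.\qed

\subsection{Products of subspaces}\label{secprod}
We obtain lower bounds for products of subspaces from sumsets by means of valuations. For this method compare \cite{BCZ}, 4.

Let $\Lambda$ be algebraically closed, and let $z=(z_1,\dotsc,z_s)$ be a tuple in an extension field with $\trdeg_{\Lambda}\Lambda(z)=n$. At a smooth $\Lambda$-point $\zeta$ of the locus of $z$, some $n$ of the functions $z_i-\zeta_i$ are local parameters. Expand functions as power series in these parameters and take the lexicographically least exponent. This defines a valuation $\omega:\Lambda(z)^{\times}\rightarrow\ZZ^n$ with residue field $\Lambda$. For a finite-dimensional $\Lambda$-subspace $L$ we write $\omega(L)$ for the set of values of its nonzero elements. Then
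\begin{equation*}
|\omega(L)|=\dim L,\qquad \omega(LL')\supseteq\omega(L)+\omega(L').
\end{equation*}
Each unit vector of $\ZZ^n$ is of the form $\omega(z_i-\zeta_i)$.

Ruzsa \cite{Ruzsa} proves the following inequality. If $A,A'\subset\mathbb{R}^d$ are finite and nonempty, $|A|\geq|A'|$, and $A+A'$ lies in no affine hyperplane, then
\begin{equation}\label{glruzsa}
|A+A'|\geq |A|+d|A'|-\frac{d(d+1)}{2}.
\end{equation}

\begin{lemma}\label{lemlower}
Let $x,y\in\PP^{N-1}(\Omega)$ and $t=\min(\rho_{\Lambda}(x),\rho_{\Lambda}(y))$. Let $1\leq d\leq t$ and assume $\trdeg_{\Lambda}\Lambda(x,y)\geq d$. Then
\begin{equation*}
\dim L_{\Lambda}(x)L_{\Lambda}(y)\geq\frac{(d+1)t}{2}.
\end{equation*}
\end{lemma}
\begin{proof}
Apply the construction to the coordinates of $x$ and $y$. Let $A=\omega(L_{\Lambda}(x))$ and $A'=\omega(L_{\Lambda}(y))$. Both sets contain $0$, and their union contains all unit vectors of $\ZZ^n$, where $n\geq d$. A general linear map $\mathbb{R}^n\rightarrow\mathbb{R}^d$ is surjective, and is injective on $A+A'\supseteq A\cup A'$. Applying (\ref{glruzsa}) to the images gives
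\begin{equation*}
|A+A'|\geq (d+1)t-\frac{d(d+1)}{2}\geq\frac{(d+1)t}{2}.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorem \ref{thmci} (2)}
Let $B\in U(k)$ and $n=m+1$. We count points of a sumset by decomposing into simplices, as in \cite{MR}.

{\bf Claim.} {\it Let $A\subset\mathbb{R}^n$ be a set of $w$ points that lies in no affine hyperplane. Then there are $w-n$ simplices of dimension $n$ with vertices in $A$ and pairwise disjoint interiors.}

This is clear for $w=n+1$. For $w>n+1$ there is an affine dependence in $A$ that involves a vertex $u$ of the convex hull. Then $A\setminus\{u\}$ lies in no hyperplane, and $u$ lies strictly beyond some facet of its convex hull. The point $u$ and $n$ affinely independent vertices of this facet span a simplex whose interior is disjoint from that convex hull. The claim follows by induction.

Assume that (2) fails, and let $x$ be the generic point of an $n$-dimensional subvariety of the intersection. Then $w=\rho_k(x)\leq M$. For $y=x^{(q)}$ we have $B(x,y)=0$ and $L_k(y)=\{f^q\mid f\in L_k(x)\}$, so that $\rho_k(y)=w$. Let $\omega$ be the valuation of Section \ref{secprod} for the coordinates of $x$. The set $A=\omega(L_k(x))\subset\ZZ^n$ has $w$ elements and contains $0$ and the unit vectors. The claim provides $w-n\geq w/(m+2)$ simplices.

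Let $\Delta$ be one of them, with vertices $u_0,\dotsc,u_n$. The set $\omega(L_k(x)^aL_k(y)^a)$ contains all points
\begin{equation*}
\sum_{l=0}^n(i_l+qj_l)u_l\qquad\text{with integers }i_l\geq 1,\ j_l\geq 0,\ \sum_l i_l=\sum_l j_l=a.
\end{equation*}
They lie in the interior of the dilated simplex $a(q+1)\Delta$. They are distinct because $q>a$ and the $u_l$ are affinely independent. Summing over the simplices and using (\ref{gla}), we obtain
\begin{equation*}
\dim L_k(x)^aL_k(y)^a\geq\frac{w}{m+2}\binom{a-1}{n}\binom{a+n}{n}>2Cw.
\end{equation*}
This contradicts Lemma \ref{lemupper} (1).\qed

\section{Curves of small gonality}
In this section we prove Theorem \ref{thmci} (3). The plan is as follows. We first turn a sequence of counterexamples into a single point $x$ over a field with two filtrations. In Proposition \ref{propjump} we show that along each filtration the rank of $x$ makes a large jump from a small value. We then combine the two jumps to contradict Lemma \ref{lemupper} (2).

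\subsection{Two filtrations}
Let $K=k(c^{1/p^{\infty}})$ be the perfect closure of $k(c)$. Write $f\in K^{\times}$ as a quotient of coprime elements of $k[c^{1/p^j}]$ for some $j$. Let $h(f)\in\ZZ[1/p]$ be the larger of their degrees in $c$, and let $h(0)=0$. Then $h(f+g)$ and $h(fg)$ are at most $h(f)+h(g)$. Moreover $h(1/f)=h(f)$ and $h(f^q)=qh(f)$.

The rationality of $k(c)$ enters through the following lemma.

\begin{lemma}\label{lemsmall}
Let $u\in p^{\ZZ}$. Let $f_1,\dotsc,f_n\in K$ be linearly dependent over $k(c^u)$, with $h(f_i)\leq H$ for all $i$. Then they satisfy a nontrivial linear relation with coefficients $\lambda_i\in k(c^u)$ such that $h(\lambda_i)\leq n^2H$.
\end{lemma}
\begin{proof}
Multiplying by the product of the denominators, we obtain elements $g_i\in k[c^{1/p^{\infty}}]$ of degree at most $nH$. Write $g_i=\sum_jc^jg_{ij}$, where $j\in\ZZ[1/p]$ with $0\leq j<u$, and where $g_{ij}\in k[c^u]$ has degree at most $nH$ in $c$. The $c^j$ are linearly independent over $k(c^u)$. Thus the relations are the solutions of the system $\sum_i\lambda_ig_{ij}=0$. By Cramer's rule there is a nonzero solution whose nonzero entries are, up to sign, minors of $(g_{ij})$ of size less than $n$.
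\end{proof}

Fix $D$, and assume that there is no $q_0$ for which Theorem \ref{thmci} (3) holds for all $k$ and all $B\in U(k)$. Then for $\nu\in\mathbb{N}$ there are algebraically closed fields $k_{\nu}$, powers $q_{\nu}\rightarrow\infty$ of their characteristics, tuples $B^{\nu}\in U(k_{\nu})$, and points $x_{\nu}$ of $X_{q_{\nu}}(B^{\nu})$ of degree at most $D$ over $k_{\nu}(c)$ with $\rho_{k_{\nu}}(x_{\nu})>M$. Let $K_{\nu}$ be the perfect closure of $k_{\nu}(c)$ and $\overline{K}_{\nu}$ an algebraic closure.

Fix a non-principal ultrafilter on $\mathbb{N}$. The words ``almost all'' refer to it. Let $\kk\subset\KK$ be the ultraproducts of the $k_{\nu}$ and of the $K_{\nu}$. The field $\kk$ is algebraically closed. Let $\Omega$ be the algebraic closure of $\KK$ in the ultraproduct of the $\overline{K}_{\nu}$. The maps $f\mapsto f^{q_{\nu}}$ induce an automorphism $\sigma$ of $\Omega$ with $\sigma(\kk)=\kk$ and $\sigma(\KK)=\KK$.

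The complement of $U$ is defined by finitely many polynomials over $\ZZ$, so the $B^{\nu}$ define an element $B\in U(\kk)$. As the degrees of the $x_{\nu}$ are bounded, they define a point $x\in\PP^{N-1}(\Omega)$. With $y=\sigma(x)$ we have
\begin{equation}\label{glx}
B(x,y)=0,\qquad\rho_{\kk}(x)>M.
\end{equation}

Let $\ZZ^*$ be the ultrapower of $\ZZ$. It is a totally ordered group in which $e+1$ is the successor of $e$. For $e=(e_{\nu})\in\ZZ^*$ define subfields of $\KK$ by
\begin{align*}
F_e^0&=\{(f_{\nu})\mid f_{\nu}\in k_{\nu}(c^{q_{\nu}^{e_{\nu}}})\text{ for almost all }\nu\},\\
G_e^0&=\{(f_{\nu})\mid\text{there is }n\in\mathbb{N}\text{ with }h(f_{\nu})\leq nq_{\nu}^{-e_{\nu}}\text{ for almost all }\nu\}.
\end{align*}
Let $F_e$ and $G_e$ be their algebraic closures in $\Omega$. Both families decrease with $e$, all these fields contain $\kk$, and
\begin{equation}\label{glshift}
\sigma(F_e)=F_{e+1},\qquad\sigma(G_e)=G_{e-1}.
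\end{equation}

\begin{lemma}\label{lemfil}
\begin{enumerate}
\item For every $z\in\Omega\setminus\kk$ there is a largest $e$ with $z\in F_e$, and a largest $e$ with $z\in G_e$.
\item For all $e,e'\in\ZZ^*$, the fields $F_e$ and $G_{e'}$ are algebraically independent over $F_e\cap G_{e'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each of the fields is algebraically closed and stable under $\Aut(\Omega/\KK)$. So it contains $z$ if and only if it contains the coefficients of the minimal polynomial of $z$ over $\KK$. Not all of these lie in $\kk$. For (1) we may therefore assume that $z=(z_{\nu})\in\KK$ and that no $z_{\nu}$ is constant.

Let $e_{\nu}$ be maximal with $z_{\nu}\in k_{\nu}(c^{q_{\nu}^{e_{\nu}}})$. Then $z\in F_e$. The element $z_{\nu}$ is purely inseparable over $k_{\nu}(c^{q_{\nu}^{e_{\nu}+2}})$, and its $q_{\nu}$-th power does not lie in this field. So its degree over this field exceeds $q_{\nu}$. As $q_{\nu}\rightarrow\infty$, we obtain $z\notin F_{e+2}$. The largest index is thus $e$ or $e+1$.

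For the second family we first note that $G_e\cap\KK=G_e^0$ for every $e$. Indeed, let $f\in\KK^{\times}$ satisfy an equation $\sum_{i=0}^n b_if^i=0$ with $b_i\in G_e^0$ and $b_0b_n\neq 0$. After clearing denominators, the components of the $b_i$ are polynomials in a root of $c$, and the $b_i$ still lie in $G_e^0$. For almost all $\nu$, the numerator of $f_{\nu}$ divides $b_{0,\nu}$ and its denominator divides $b_{n,\nu}$. Hence $f\in G_e^0$. Now let $e_{\nu}$ be maximal with $h(z_{\nu})\leq q_{\nu}^{-e_{\nu}}$. Then $z\in G_e$. From $h(z_{\nu})>q_{\nu}\cdot q_{\nu}^{-e_{\nu}-2}$ we obtain $z\notin G_{e+2}$. This proves (1).

For (2), choose a transcendence basis of $G_{e'}$ over $F_e\cap G_{e'}$ that is contained in $G_{e'}^0$. Assume that it is algebraically dependent over $F_e$. Then it is algebraically dependent over $F_e^0$. Thus finitely many distinct monomials $f_1,\dotsc,f_n\in G_{e'}^0$ in this basis are linearly dependent over $F_e^0$. Apply Lemma \ref{lemsmall} to their components, for almost all $\nu$. As $n$ does not depend on $\nu$, we obtain a nontrivial relation with coefficients in $F_e^0\cap G_{e'}^0$. This contradicts the choice of the basis.
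\end{proof}

\subsection{Jumps of the rank}
\begin{prop}\label{propjump}
Let $(\Lambda_e)$ be one of the families $(F_e)$ and $(G_e)$. Let $\lambda\geq 2$ be an integer with $\mu(\lambda)\leq M$. Then there is an $e\in\ZZ^*$ with
\begin{equation*}
\rho_{\Lambda_{e-1}}(x)\leq\mu(\lambda),\qquad\rho_{\Lambda_e}(x)>\lambda\rho_{\Lambda_{e-1}}(x).
\end{equation*}
\end{prop}
\begin{proof}
We first list the places where the rank changes. Let $P_0\subset\Omega^N$ be the line $x$. Assume that $P_{i-1}$ has been constructed and is not defined over $\kk$. Lemma \ref{lemfil} (1), applied to the ratios of its Pl\"ucker coordinates, gives a largest index $e_i-1$ such that $P_{i-1}$ is defined over $\Lambda_{e_i-1}$. Let $P_i=H_{\Lambda_{e_i}}(x)$. The $e_i$ are strictly increasing, and
\begin{equation*}
H_{\Lambda_{e_i-1}}(x)=P_{i-1}\subsetneq P_i.
\end{equation*}
The process ends with a subspace $P_l$ that is defined over $\kk$, and then $P_l=H_{\kk}(x)$. For $t_i=\dim P_i$ we obtain from (\ref{glx}) that
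\begin{equation*}
1=t_0<t_1<\dotsb<t_l,\qquad t_l>M.
\end{equation*}

If $\Lambda'\subseteq\Lambda$ are algebraically closed and $x$ has the same transcendence degree over both, then $\Lambda'(x)$ and $\Lambda$ are linearly disjoint over $\Lambda'$. In this case $\rho_{\Lambda'}(x)=\rho_{\Lambda}(x)$. Hence the transcendence degree of $x$ grows at each $e_i$, and over $\Lambda_{e_i}$ it is at least $i$.

Assume that the proposition is false, and let $d=2C(1+\lambda)$. Then $\lambda^d=\mu(\lambda)<t_l$. Induction on $i$ shows that for $1\leq i\leq d$ we have $i\leq l$ and $t_i\leq\lambda t_{i-1}\leq\lambda^i$. In particular,
\begin{equation*}
d\leq t_{d-1}<t_d\leq\lambda t_{d-1}\leq M.
\end{equation*}
For the first family let $\Lambda=F_{e_d}$. By (\ref{glshift}) we have $\rho_{\Lambda}(x)=t_d$ and $\rho_{\Lambda}(y)=t_{d-1}$, and $x$ has transcendence degree at least $d$ over $\Lambda$. For the second family let $\Lambda=G_{e_d-1}=\sigma(G_{e_d})$. Then the same holds with $x$ and $y$ interchanged. In both cases Lemma \ref{lemlower} and Lemma \ref{lemupper} (1) give
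\begin{equation*}
\frac{(d+1)t_{d-1}}{2}\leq\dim L_{\Lambda}(x)L_{\Lambda}(y)\leq C(1+\lambda)t_{d-1}=\frac{d\,t_{d-1}}{2},
\end{equation*}
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmci} (3)}
Apply Proposition \ref{propjump} to $(F_e)$ with $\lambda=2C$, and let $F=F_e$ for the resulting index. Apply it to $(G_e)$ with $\lambda=2C\mu_1$, and let $G=G_{e-1}$ for the resulting index. Let $s=\rho_F(y)$ and $t=\rho_G(x)$. Using (\ref{glshift}) we obtain
\begin{equation}\label{glst}
s\leq\mu_1,\qquad\rho_F(x)>2Cs,\qquad t\leq\mu_2,\qquad\rho_G(y)>2Cst.
\end{equation}
Let $\Lambda=F\cap G$, which is algebraically closed and contains $\kk$. Let $n_1=2Cs+1$ and $n_2=2Ct+1$. We construct an $n_1\times n_2$ array of zeros of $B$ over $F$.

Let $Q=H_F(y)\subseteq F^N$, a subspace of dimension $s$. The sum of all its conjugates under $\Aut(F/\Lambda)$ is defined over the fixed field of this group, which is $\Lambda$. Its extension to $\Omega$ contains $y$. So its dimension is at least
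\begin{equation*}
\rho_{\Lambda}(y)\geq\rho_G(y)>(n_2-1)s.
\end{equation*}
We can therefore choose $\iota_1,\dotsc,\iota_{n_2}\in\Aut(F/\Lambda)$ such that the subspaces $Q_j=\iota_j(Q)$ satisfy
\begin{equation}\label{glQ}
Q_j\not\subseteq Q_1+\dotsb+Q_{j-1}.
\end{equation}

Let $P=H_G(x)$, a $G$-valued point of the Grassmannian $\Gr$ of $t$-dimensional subspaces. Let $Z\subseteq\Gr_F$ be the locus of $P$ over $F$. By Lemma \ref{lemfil} (2), its dimension is that of the locus of $P$ over $\Lambda$. The latter is geometrically irreducible, so $Z$ is its base change to $F$. In particular, $Z(F)$ is stable under $\Aut(F/\Lambda)$.

Let $W\subseteq(\Gr\times\PP^{N-1}\times\PP^{N-1})_F$ be the locus of $(P,x,y)$ over $F$, and let $W_j=\iota_j(W)$. Recall that $B$ has coefficients in $\Lambda$. Hence each $W_j$ is an irreducible variety over $F$ with the following properties.
\begin{itemize}
\item[(a)] The first projection maps $W_j$ dominantly to $Z$.
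\item[(b)] Every $(P',x',y')\in W_j(F)$ satisfies $x'\in P'$ and $B(x',y')=0$.
\item[(c)] The points $x'$ that occur span a subspace of $F^N$ of dimension $\rho_F(x)\geq n_1$. The points $y'$ that occur span $Q_j$.
\end{itemize}

For $i=1,\dotsc,n_1$ we now choose successively a point $P_i\in Z(F)$ and, for all $j$, points $(P_i,x_{ij},y_{ij})\in W_j(F)$ such that
\begin{equation}\label{glchoice}
x_{ij}\notin\langle x_{1j},\dotsc,x_{i-1,j}\rangle,\qquad y_{ij}\notin Q_1+\dotsb+Q_{j-1}.
\end{equation}
This is possible. By (c) and (\ref{glQ}), each of the two conditions defines a nonempty open subset of $W_j$. By (a), the image of their intersection contains a dense open subset of $Z$. We take $P_i$ in the intersection of these $n_2$ open subsets.

Represent the $x_{ij}$ and $y_{ij}$ by vectors. The tensors $x_{ij}\otimes y_{ij}$ are linearly independent. Indeed, given a nontrivial relation, let $j$ be the largest second index that occurs, and reduce modulo $F^N\otimes(Q_1+\dotsb+Q_{j-1})$. We obtain a nontrivial relation $\sum_i\lambda_ix_{ij}\otimes\overline{y}_{ij}=0$. By (\ref{glchoice}), the $x_{ij}$ for this $j$ are linearly independent and the $\overline{y}_{ij}$ are nonzero. So no such relation exists.

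All $x_{ij}$ lie in $\sum_iP_i$, which has dimension at most $n_1t$. All $y_{ij}$ lie in $\sum_jQ_j$, which has dimension at most $n_2s$. By (\ref{glst}) and the choice of $M$, both numbers are at most $M$. Lemma \ref{lemupper} (2) now gives
\begin{equation*}
n_1n_2\leq C(n_1t+n_2s)=\frac{n_1(n_2-1)}{2}+\frac{n_2(n_1-1)}{2}<n_1n_2.
\end{equation*}
This contradiction proves the existence of $q_0$.\qed

\section{Rational subvarieties}
To pass from curves to varieties of higher dimension we specialize one variable at a time.

\begin{lemma}\label{lemspec}
Let $n\geq 2$, let $L$ be an extension of $k(t_1,\dotsc,t_n)$ of degree at most $D$, and let $X\subseteq\PP^{N-1}_k$ be closed. For every $x\in X(L)$ there are an extension $L'$ of $k(t_1,\dotsc,t_{n-1})$ of degree at most $D$ and a point $x'\in X(L')$ with $\rho_k(x')=\rho_k(x)$.
\end{lemma}
\begin{proof}
Fix a basis of $L$ over $k(t_1,\dotsc,t_n)$. The space $L_k(x)$ is finite-dimensional over $k$. So the matrices of multiplication by its elements have a common denominator $g\in k[t_1,\dotsc,t_n]$ and numerators of bounded degree. Thus the coefficients of the characteristic polynomial of any $f\in L_k(x)$ have the form $g'/g^j$, with $\deg g'$ bounded independently of $f$.

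Choose $l$ larger than this bound and than $\deg g$. Then the irreducible polynomial $t_n-t_1^l$ divides neither $g$ nor any nonzero $g'$. Extend the corresponding valuation to $L$, and let $L'$ be the residue field. It has degree at most $D$ over $k(t_1,\dotsc,t_{n-1})$. The characteristic polynomial of a nonzero $f\in L_k(x)$ has integral coefficients, and its constant term is a unit. Hence $f$ is a unit. So reduction is defined and injective on $L_k(x)$, and we let $x'$ be the reduction of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmm}]
We may assume $\dim S\geq 1$. The rational map is a point $x\in X(k(S))$. Repeated use of Lemma \ref{lemspec}, followed by Theorem \ref{thmci} (3), shows that $\rho_k(x)\leq M$. The image of the map lies in the intersection of $X$ with $\PP(H_k(x))$. By Theorem \ref{thmci} (2) this intersection has dimension at most $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
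Let $X$ be given by Theorem \ref{thmci} for $m=1$ over $\overline{\mathbb{F}}_p$. It is smooth and rationally connected, and its dimension $n=N-r-1$ depends neither on $p$ nor on $D$. The proof of Theorem \ref{thmm} uses only assertions (2) and (3) of Theorem \ref{thmci}. So it applies to $X_k$ and proves the second assertion.

Let $\Gamma\subset X_k$ be a curve of gonality at most $D$. By Theorem \ref{thmci} (3), applied to its generic point, $\Gamma$ lies in a linear space $\Pi$ of dimension less than $M$. By Theorem \ref{thmci} (2), it is an irreducible component of $X_k\cap\Pi$. The degrees of the irreducible components of an intersection of two projective varieties add up to at most the product of their degrees, see \cite{Fulton}, Example 12.3.1. Hence $\deg\Gamma\leq\deg X$.
\end{proof}

\end{document}
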